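# Non-Intersecting Polymers on an Interval: the Lyapunov Spectrum of the Open KPZ Equation from Yang–Baxter Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stationary measure and the growth speed of the KPZ equation on an interval have been determined in recent years. The speed is the first Lyapunov exponent of the underlying stochastic heat equation. The other exponents govern the synchronization of solutions and the free energy of non-intersecting polymers between two walls.

We compute all of these exponents, for every length of the interval and for arbitrary Robin or Dirichlet boundary conditions. They are expressed through Wronskians of Mellin–Barnes integrals. In particular, we obtain the exact rate in the one force–one solution principle for the open KPZ equation, together with its phase diagram.

The proof constructs a stationary measure for $k$ non-intersecting log-gamma polymers on a strip, as the output of a queue model with $k$ rows. A Yang–Baxter equation gives the stationarity, and a degeneration of the same equation evaluates the partition function.

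## 1. Introduction

### 1.1. Background

The *open KPZ equation* describes the interface $h=\log Z$, where $Z$ solves the stochastic heat equation on $[0,L]$:

$$
\partial_tZ=\tfrac12\partial_x^2Z+Z\xi,\qquad \partial_xZ\big|_{x=0}=(u-\tfrac12)Z,\qquad \partial_xZ\big|_{x=L}=-(v-\tfrac12)Z. \tag{1.1}
$$

Here $\xi$ is space-time white noise; see Corwin–Shen [CS18] and Parekh [Par19]. We allow $u,v\in(-\infty,\infty]$, where $\infty$ stands for the Dirichlet condition.

The propagator of (1.1) is a random compact operator. Its singular values have deterministic exponential rates $\gamma_1\ge\gamma_2\ge\cdots$, the *Lyapunov exponents*. The first is the speed of the interface. The gap $\gamma_1-\gamma_2$ is the rate at which two interfaces driven by the same noise become parallel. The sum $\Lambda_k=\gamma_1+\dots+\gamma_k$ is the quenched free energy of $k$ non-intersecting directed polymers in $[0,L]$.

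The case $k=1$ is well understood. Corwin–Knizel [CK24] constructed the stationary measure. Barraquand–Corwin–Yang [BCY24] found its analog for the log-gamma polymer on a strip, whose phase diagram was established by Bryc–Wesołowski [BW26]. A formula for $\gamma_1$ is due to Barraquand [Bar24]; see also Barraquand–Le Doussal [BLD25]. Ergodicity was studied by Knizel–Matetski [KM22] and Parekh [Par22]. The latter work proves the one force–one solution principle, without identifying its rate.

The study of many non-intersecting polymers goes back to the replica computations of Kardar [Kar87] and Emig–Kardar [EK01] in infinite volume. Barraquand–Le Doussal [BLD23] found stationary measures on the whole line. More recently, De Luca–Le Doussal [DLD26] studied two polymers on a cylinder, and Mu–Saberi–Kardar [MSK26] took a spectral approach to the many-polymer problem. On an interval, to our knowledge, no exponent other than $\gamma_1$ has been computed for any boundary condition.

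### 1.2. Main results and methods

We write $\Gamma(a\pm s)=\Gamma(a+s)\Gamma(a-s)$, and likewise take a product over all signs when there are several. Define

$$
f_j(L)=\frac1{2\pi \mathrm i}\int_{\mathcal C}\frac{\Gamma(u\pm s)\Gamma(v\pm s)}{\Gamma(\pm2s)}\,\sin^{2j-2}(\pi s)\,e^{Ls^2}ds,\qquad \tau_k=\det\big[\partial_L^{\,i-1}f_j\big]_{i,j=1}^k, \tag{1.2}
$$

and $\tau_0=1$. The factor $\Gamma(u\pm s)$ is omitted when $u=\infty$, and similarly for $v$. For $u,v>0$ the contour $\mathcal C$ is the imaginary axis. In general it is the Barnes contour of Definition 4.4. We prove the following.

- For all $k\ge1$ and $L>0$ (Theorem 5.2),
$$
\gamma_k=-\frac1{24}+\frac12\,\partial_L\log\Big|\frac{\tau_k(L)}{\tau_{k-1}(L)}\Big|. \tag{1.3}
$$
On the lines where $2u$, $2v$, or $u+v$ is a nonpositive integer, the contour is pinched, and $\gamma_k$ is the continuous extension of (1.3).

- For two Dirichlet walls (Corollary 5.3),
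$$
\gamma_k=-\frac{\pi^2k^2}{2L^2}-\frac{4k-1}{4L}-\frac1{24}. \tag{1.4}
$$

- The synchronization rate is exactly $\frac12\partial_L\log|\tau_1^2/\tau_2|$ (Corollary 5.4). For $u\le v$ off the exceptional lines, it has the following expansion as $L\to\infty$, with error $O(L^{-2})$ (Corollary 5.5):

| $0<u\le v$ | $u<0<v$ | $u<v<0$ | $u=v<0$ |
|---|---|---|---|
| $\dfrac1L$ | $\dfrac{u^2}2+\dfrac3{4L}$ | $\dfrac{u^2-v^2}2$ | $\dfrac1L$ |

- The log-gamma polymer on a strip satisfies an exact analog of (1.3) at finite width (Theorem 4.6). For $u,v>0$ we construct its stationary measure on $k$-dimensional spaces of solutions (Theorem 3.4).

The strategy resembles that of Aggarwal–Nicoletti–Petrov [ANP23], who treat colored particle systems on the ring and the line. They obtain a stationary measure as the output of an auxiliary queue model, through which the dynamics passes by the Yang–Baxter equation. Here the output is a random subspace in place of a particle configuration.

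1. We define a queue model with $k$ rows. A volume-preserving local move exchanges two neighboring spectral parameters while absorbing one polymer weight.
2. We attach a linear system to each state of the model. Its solution space has dimension $k$, and the local move acts on it by the polymer recursion. Hence the sum of the first $k$ exponents is a logarithmic derivative of the partition function.
3. We send one row to infinity in the Yang–Baxter equation, much as [ANP23] does with the arrows of one color. This lowers $k$ by one and evaluates the partition function.
4. We show that Lyapunov exponents converge in the limit from the strip to (1.1).

### 1.3. Related work

For $k=1$ our queue model is the two-layer measure of [BCY24], written in terms of ratios of the layers, and (1.3) is the formula of [Bar24]. The local move is assembled from the geometric RSK and Bender–Knuth transformations; see Noumi–Yamada [NY04] and O'Connell–Seppäläinen–Zygouras [OSZ14]. Encoding such moves by bidiagonal matrices is also an idea of [NY04]. The bulk queue weight is a version of the Baxter kernel for $\mathfrak{so}_{2k+1}$ of Gerasimov–Lebedev–Oblezin [GLO08]. The corresponding Whittaker functions entered polymer theory in the work of Bisi–Zygouras [BZ19].

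### 1.4. Outline

Section 2 introduces the queue model and proves the Yang–Baxter equation. Section 3 constructs the stationary measure, and Section 4 computes the partition function. Section 5 derives the results on (1.1). The convergence of Lyapunov exponents used there is proved in Appendix A.

## 2. Queue weights and Yang–Baxter equation

This section defines the queue model and its local moves. Throughout Sections 2–4 we fix $k\ge1$ and $N\ge2k$.

### 2.1. Queue weights

The letters $\mu,\nu,\kappa,\zeta$ denote vectors with positive entries, possibly empty. We write $\ell(\mu)$ for the number of entries and $|\mu|$ for their product. Integrals are taken against the logarithmic volume $d\mu=\prod_i d\mu_i/\mu_i$.

When $\ell(\mu)-\ell(\nu)\in\{0,1\}$, set

$$
E(\mu,\nu)=\sum_{i\le\ell(\nu)}\frac{\nu_i}{\mu_i}+\sum_{i<\ell(\mu)}\frac{\mu_{i+1}}{\nu_i}.
$$

The *queue weight* with spectral parameter $a$ is

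$$
W_a(\mu,\nu,\mu')=X^{-a}\exp\Big(-E(\mu,\nu)-E(\mu',\nu)-\frac{\mathbf 1_{\ell(\nu)=k}}{\nu_k}\Big),\qquad X=\frac{|\mu||\mu'|}{|\nu|^2}. \tag{2.1}
$$

**Definition 2.1 (Queue model).** Let $k_j=\min(k,\,j+1,\,N+1-j)$ for $-1\le j\le N+1$. A *state* assigns a vector $\mu^j$ of length $k_j$ to each position $j$. It also assigns a vector $\nu^j$ of length $\min(k_{j-1},k_j)$ to each edge $(j-1,j)$. Its weight is

$$
\prod_{j=0}^{N+1}W_{a_j}(\mu^{j-1},\nu^j,\mu^j).
$$

The integral of this weight is the *partition function* $\mathcal Z(a_0,\dots,a_{N+1})$. We write $X_j$ for the quantity $X$ on the edge $(j-1,j)$. A position is *full* if $k_j=k$. There are at least three full positions.

**Lemma 2.2.** *If all $a_j>0$, then $\mathcal Z<\infty$, and the logarithms of all entries have exponential tails under the normalized weight.*

*Proof.* In logarithmic coordinates the weight is $e^{-F}$, where $F$ is a linear form plus a sum of exponentials of linear forms. Since $F$ is convex, it suffices to show that it tends to $+\infty$ along every ray.

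Suppose it does not along some direction, whose components we denote by $\hat\mu^j_i,\hat\nu^j_i$. Then $\hat\mu_{i+1}\le\hat\nu_i\le\hat\mu_i$ at both ends of every edge, and $\hat\nu_k\ge0$ wherever this entry exists. Downward induction on $i$ shows that all components are nonnegative.

The linear part of $F$ is $\sum_ja_j\log X_j$, and each of its terms is therefore nonnegative in this direction. So each term vanishes. This forces $\hat\mu^{j-1}=\hat\nu^j=\hat\mu^j$ after padding with zeros. As $\mu^{-1}$ is empty, the direction is zero. ∎

### 2.2. Yang–Baxter equation

Fix $0\le j\le N$, and abbreviate

$$
m=k_j,\qquad \mu=\mu^j,\qquad \mu^\pm=\mu^{j\pm1},\qquad \nu^-=\nu^j,\qquad \nu^+=\nu^{j+1}.
$$

Call $j$ *balanced* if both $\nu^\pm$ have length $m$, in which case $m=k$. Otherwise there is a *short* side of length $m-1$ and a *long* side of length $m$. Put

$$
S_i=\nu_i^-+\nu_i^+,\qquad H_i=1/\nu_i^-+1/\nu_i^+.
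$$

Missing entries count as zero in sums, and $H_i$ is used only when both entries exist.

**Definition 2.3 (Exchange move).** Given $w>0$, define

$$
\bar w=\frac{\mu_1}{S_1},\qquad \kappa_i=\frac{S_{i+1}}{H_i\,\mu_{i+1}}\quad(1\le i<m). \tag{2.2}
$$

For $\sigma=\pm$ let $A^\sigma_i=1/\mu^\sigma_i+1/\kappa_{i-1}$, where $1/\kappa_0=0$. For $i<m$ let $C_i^\sigma=\kappa_i+\mu^\sigma_{i+1}$. The value $C^\sigma_m$ is defined as follows.

- If $j$ is not balanced, then on the long side $C^\sigma_m=\mu^\sigma_{m+1}$ for $m<k$, and $C_m^\sigma=1$ for $m=k$.
- If $j$ is balanced, append to $\kappa$ the entry $\kappa_k=(A_k^-\nu_k^-+A_k^+\nu_k^+)/H_k$, and let $C_k^\pm=\kappa_k$.

The move sends $(w,\nu^-,\mu,\nu^+)$ to $(\bar w,\bar\nu^-,\bar\mu,\bar\nu^+)$, where

$$
\bar\nu^\sigma_i=\frac{C^\sigma_i}{A^\sigma_i\nu^\sigma_i},\qquad \bar\mu_1=w\bar S_1,\qquad \bar\mu_{i+1}=\frac{\bar S_{i+1}}{\bar H_i\,\kappa_i}\quad(1\le i<m). \tag{2.3}
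$$

Here $\bar S,\bar H$ are formed from $\bar\nu^\pm$.

Let $g_\theta(w)=w^{-\theta}e^{-1/w}/\Gamma(\theta)$ be the inverse gamma density with respect to $dw/w$.

**Proposition 2.4 (Yang–Baxter equation).** *For fixed $\mu^\pm$, the exchange move is a volume-preserving involution. For $a+b>0$,*

$$
g_{a+b}(w)\,W_a(\mu^-,\nu^-,\mu)\,W_b(\mu,\nu^+,\mu^+)=g_{a+b}(\bar w)\,W_b(\mu^-,\bar\nu^-,\bar\mu)\,W_a(\bar\mu,\bar\nu^+,\mu^+). \tag{2.4}
$$

*Proof.* For fixed $\nu^\pm$, the substitution $\mu\mapsto(\bar w,\kappa_1,\dots,\kappa_{m-1})$ preserves volume. In these coordinates the move swaps $w$ and $\bar w$, fixes $\kappa_1,\dots,\kappa_{m-1}$, and replaces $\nu^\pm$ by $\bar\nu^\pm$. By (2.2),

$$
E(\mu,\nu^-)+E(\mu,\nu^+)=\frac1{\bar w}+\sum_{i<m}\Big(\kappa_iH_i+\frac{S_{i+1}}{\kappa_i}\Big).
$$

So the exponential factor on the left of (2.4) is $e^{-\mathcal E}$, with

$$
\mathcal E=\frac1w+\frac1{\bar w}+\sum_{\sigma,i}\Big(A_i^\sigma\nu_i^\sigma+\frac{C_i^\sigma}{\nu_i^\sigma}\Big),
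$$

except that in the balanced case $C_k^\sigma$ must be read as $1$ in this sum.

Set aside the pair $(\nu_k^-,\nu_k^+)$ of the balanced case. On every other entry, $\nu\mapsto C/(A\nu)$ is a volume-preserving involution which swaps the two corresponding terms of $\mathcal E$.

For the remaining pair, the definition of $\kappa_k$ gives

$$
\sum_\sigma A_k^\sigma\bar\nu_k^\sigma=\kappa_kH_k=\sum_\sigma A_k^\sigma\nu_k^\sigma,\qquad \bar H_k=\frac1{\kappa_k}\sum_\sigma A_k^\sigma\nu_k^\sigma=H_k.
$$

Thus $\mathcal E$ and $\kappa_k$ are preserved, and the map is an involution. It sends $r=\nu_k^-/\nu_k^+$ to $A_k^+/(A_k^-r)$ and multiplies $\nu_k^+$ by a function of $r$. Hence it preserves volume.

It remains to compare the power factors. Let $P=\kappa_1\cdots\kappa_{m-1}$. Let $(H,c)=(H_k,\kappa_k)$ in the balanced case, and $(H,c)=(1,1)$ otherwise. Since $A_i^\sigma=C_{i-1}^\sigma/(\mu_i^\sigma\kappa_{i-1})$ for $i\ge2$, multiplying out (2.2) and (2.3) gives

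$$
|\mu|=\frac{\bar wH\,|\nu^-||\nu^+|}P,\qquad |\bar\mu|=\frac{wH\,|\bar\nu^-||\bar\nu^+|}P,\qquad |\nu^\sigma||\bar\nu^\sigma|=cP\,|\mu^\sigma|.
$$

Write $X^\sigma$ and $\bar X^\sigma$ for the values of $X$ on side $\sigma$ before and after the move. Then

$$
wX^\sigma=\frac{w\bar wH\,|\mu^\sigma||\nu^{-\sigma}|}{P\,|\nu^\sigma|}=\bar w\bar X^{-\sigma},
$$

which completes the proof of (2.4). ∎

At the two walls the parameters must stay in place. For $j\in\{0,N\}$ we have $m=1$, and we define the *reflection move* by

$$
\bar\nu^\pm=\nu^\pm,\qquad \bar\mu_1=wS_1,\qquad \bar w=\mu_1/S_1.
$$

**Proposition 2.5 (Reflection equation).** *The reflection move is a volume-preserving involution. It satisfies (2.4) with $a$ and $b$ left unexchanged on the right-hand side.*

*Proof.* In the coordinates $(w,\bar w)$ the move is a swap. The exponential factor depends on these variables through $1/w+1/\bar w$, and $wX^\sigma=\bar w\bar X^\sigma$. ∎

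## 3. Stationarity of the queue model

We now show that the local moves drive $k$ solutions of the polymer recursion at once. From here on $N$ is even.

### 3.1. Log-gamma polymer on a strip

Fix $\alpha>0$ and $u,v>-\alpha$. The *sites* are the pairs $(t,j)$ with $t\ge0$, $0\le j\le N$, and $t+j$ odd. They carry independent inverse gamma weights $w_{t,j}$. The parameter is $\alpha+u$ for $j=0$, it is $\alpha+v$ for $j=N$, and it is $2\alpha$ otherwise. The polymer recursion is

$$
z(t,j)=w_{t,j}\big(z(t-1,j-1)+z(t-1,j+1)\big),\qquad z(\cdot,-1)=z(\cdot,N+1)=0. \tag{3.1}
$$

Let $T_n$ be the matrix of size $N/2$ which takes $z(2n-2,\cdot)$ to $z(2n,\cdot)$. The sum of the first $k$ Lyapunov exponents is the almost sure limit

$$
\lambda_k=\lim_{n\to\infty}\frac1n\log\big\|\wedge^k(T_n\cdots T_1)\big\|.
$$

By the Lindström–Gessel–Viennot lemma, the entries of this exterior power are sums over $k$-tuples of disjoint paths. In two steps all paths can return to their sites, or any one of them can move to a free neighboring site. So all entries are positive once $n$ is large. The path expansion also shows that $\lambda_k$ is nonincreasing in $u$ and $v$.

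**Lemma 3.1.** *For every nonzero $p\in\wedge^k\mathbb R^{N/2}$, almost surely $\frac1n\log\|\wedge^k(T_n\cdots T_1)p\|\to\lambda_k$.*

*Proof.* By Furstenberg's theorem [Fur63], this conclusion holds for i.i.d. invertible matrices $M$ with $\mathbb E\log^+\|M^{\pm1}\|<\infty$ and no common proper invariant subspace.

Here $\det T_1$ is a nonempty sum of monomials in the weights, which gives invertibility and the moment condition. Varying the weights at time $2$ multiplies $T_1$ by an arbitrary positive diagonal matrix. So an invariant subspace of $\wedge^kT_1$ is spanned by coordinate vectors. The positivity of long products then makes it trivial. ∎

### 3.2. Output of the queue model

For $\sigma=\pm1$ and $1\le i\le\ell(\nu)$, define bidiagonal matrices by

$$
\big(U^\sigma[\mu,\nu]x\big)_i=\frac{\nu_i}{\mu_i}x_i+\sigma x_{i+1},\qquad \big(D^\sigma[\mu,\nu]x\big)_i=x_i+\sigma\frac{\mu_i}{\nu_{i-1}}x_{i-1}.
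$$

Terms involving a missing coordinate of $x$ are omitted.

Assign times to the positions $0,\dots,N$, with neighboring times differing by one. Each edge between these positions then has an earlier endpoint $e$ and a later endpoint $l$.

**Definition 3.2.** A *solution* attached to a state is a family of vectors $\varphi^j\in\mathbb R^{k_j}$, $0\le j\le N$, which satisfies on every edge

$$
\varphi^e_i=\big(D^\sigma[\mu^e,\nu]\,U^\sigma[\mu^l,\nu]\,\varphi^l\big)_i,\qquad 1\le i\le\ell(\nu). \tag{3.2}
$$

Here $\sigma=e-l$, and $\nu$ is the vector on that edge.

If an endpoint has exactly $\ell(\nu)$ coordinates, then (3.2) determines its vector uniquely from the one at the other endpoint. Working outward, we see that evaluation at any full position is an isomorphism from the space of solutions to $\mathbb R^k$.

Suppose that position $j$ is earlier than its neighbors. To *update $j$ with weight $w$* is to raise its time by two and to change the state. We use the exchange move if $0<j<N$, and the reflection move otherwise.

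**Proposition 3.3.** *An update induces an isomorphism between the old and new spaces of solutions which changes only the vector at position $j$. The new vector $\bar\varphi$ satisfies*

$$
\bar\varphi_1=w\big(\varphi_1^{j-1}+\varphi_1^{j+1}\big), \tag{3.3}
$$

*where a neighbor outside $\{0,\dots,N\}$ contributes zero.*

*Proof.* At a wall, the equation on the boundary edge only determines the value at the wall. After the update it reads (3.3).

Let $0<j<N$, and write $\varphi^\sigma=\varphi^{j+\sigma}$. The old and new equations are, in their first $\ell(\nu^\sigma)$ rows,

$$
\varphi=D^{-\sigma}[\mu,\nu^\sigma]\,U^{-\sigma}[\mu^\sigma,\nu^\sigma]\,\varphi^\sigma,\qquad\quad \varphi^\sigma=D^{\sigma}[\mu^\sigma,\bar\nu^\sigma]\,U^{\sigma}[\bar\mu,\bar\nu^\sigma]\,\bar\varphi. \tag{3.4}
$$

Adding the first rows of the two new equations gives (3.3).

We need three matrix identities, each in the rows $i\le\ell(\kappa)$. First, row $i$ of $U^{-\sigma}[\bar\nu^\sigma,\kappa]\,U^\sigma[\bar\mu,\bar\nu^\sigma]x$ is

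$$
\frac{\kappa_i}{\bar\mu_i}x_i+\sigma\Big(\frac{\kappa_i}{\bar\nu_i^\sigma}-\frac{\bar\nu^\sigma_{i+1}}{\bar\mu_{i+1}}\Big)x_{i+1}-x_{i+2}.
$$

By (2.3), this does not depend on $\sigma$. Second, row $i$ of $D^{-\sigma}[\mu,\nu^\sigma]\,D^\sigma[\nu^\sigma,\kappa]x$ is

$$
x_i+\sigma\Big(\frac{\nu_i^\sigma}{\kappa_{i-1}}-\frac{\mu_i}{\nu^\sigma_{i-1}}\Big)x_{i-1}-\frac{\mu_i}{\kappa_{i-2}}x_{i-2}.
$$

By (2.2), this does not depend on $\sigma$ either. Third,

$$
U^{-\sigma}[\mu^\sigma,\nu^\sigma]\,D^\sigma[\mu^\sigma,\bar\nu^\sigma]=D^\sigma[\nu^\sigma,\kappa]\,U^{-\sigma}[\bar\nu^\sigma,\kappa]. \tag{3.5}
$$

Indeed, both sides are tridiagonal, with $-\sigma$ above the diagonal and $\sigma\nu_i^\sigma/\bar\nu_{i-1}^\sigma$ below it. Their diagonal entries are

$$
\frac{\nu_i^\sigma}{\mu_i^\sigma}-\frac{\mu_{i+1}^\sigma}{\bar\nu_i^\sigma}\qquad\text{and}\qquad \frac{\kappa_i}{\bar\nu_i^\sigma}-\frac{\nu_i^\sigma}{\kappa_{i-1}},
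$$

which agree by (2.3).

Now take a solution of the new system. The first $\ell(\kappa)$ rows of the old equation involve only coordinates of $\varphi^\sigma$ that the new equation prescribes. Substituting and using (3.5), the right-hand side of the old equation becomes, in these rows,

$$
\big(D^{-\sigma}[\mu,\nu^\sigma]D^\sigma[\nu^\sigma,\kappa]\big)\big(U^{-\sigma}[\bar\nu^\sigma,\kappa]U^\sigma[\bar\mu,\bar\nu^\sigma]\big)\bar\varphi .
$$

This is independent of $\sigma$. Since $\ell(\kappa)=\min_\sigma\ell(\nu^\sigma)$, the two old equations are compatible and define $\varphi$.

We have obtained a linear map from new solutions to old ones. It preserves the value at a full position other than $j$, so it is an isomorphism. ∎

### 3.3. Stationary measure and Lyapunov exponents

Give the odd positions time $0$ and the even positions time $-1$. The *output* of a state is the subspace

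$$
V=\big\{(\varphi_1^j)_{j\text{ odd}}:\ \varphi\text{ is a solution}\big\}\subset\mathbb R^{N/2}.
$$

**Theorem 3.4.** *Let $u,v>0$. Sample the queue model with parameters $(a_0,\dots,a_{N+1})=(u,\alpha,\dots,\alpha,v)$, independently of the polymer weights. Then $\dim V=k$, the subspace $T_1V$ has the same law as $V$, and*

$$
\lambda_k=-\frac{\partial}{\partial a_k}\log\mathcal Z. \tag{3.6}
$$

*Proof.* At step $t=1,2,\dots$, update all positions $j$ with $t+j$ odd, using the weights $w_{t,j}$. By Propositions 2.4 and 2.5, each update preserves the law of the state. By Proposition 3.3, a solution extends to vectors $\varphi(t,j)$ at all sites, and their first coordinates satisfy (3.1). Hence the output after two steps is $T_1V$, and it has the law of $V$.

To find the dimension, suppose that the first coordinates of a solution vanish at time $0$. By (3.1) they vanish at all later times. If the first $i$ coordinates vanish at both ends of an edge, then (3.2) shows that coordinate $i+1$, when present, vanishes at the later end. By induction the whole solution vanishes from time $k-1$ on. So it is zero, and $\dim V=k$.

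Next, transport a basis of solutions. Let $\Delta_t$ be the absolute value of its determinant at whichever of $(t,k-1)$ and $(t,k)$ is a site. Both positions are full, so (3.2) gives

$$
\Delta_t/\Delta_{t-1}=|\mu^l|/|\nu^k|.
$$

The right-hand side is evaluated in the state at step $t$, and $l$ alternates between $k-1$ and $k$. Thus the increments of $\log\Delta_{2n}$ are stationary, and they are integrable by Lemma 2.2. Their mean is

$$
\mathbb E\log X_k=-\partial_{a_k}\log\mathcal Z.
$$

By the ergodic theorem, $\frac1n\log\Delta_{2n}$ converges to a random variable with this mean.

Let $p_n$ be the wedge product of the first coordinates of the basis at time $2n$. The ratio $\|p_n\|/\Delta_{2n}\in(0,\infty)$ is a function of the current state, so its law does not depend on $n$. Since $p_n=\wedge^k(T_n\cdots T_1)p_0$, Lemma 3.1 identifies the limit with $\lambda_k$. ∎

## 4. Partition function of the queue model

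In this section we turn (3.6) into a contour integral formula, and extend it to negative boundary parameters.

### 4.1. Whittaker functions

For $\ell(\mu)=\ell(\nu)=k$ and $\ell(\zeta)=k-1$, let

$$
R_s(\mu,\zeta)=\int\Big(\frac{|\nu|^2}{|\mu||\zeta|}\Big)^{s}e^{-E(\mu,\nu)-E(\nu,\zeta)-1/\nu_k}\,d\nu.
$$

Starting from $\Psi_\varnothing=1$, define

$$
\Psi_{s_1,\dots,s_k}(\mu)=\int R_{s_k}(\mu,\zeta)\,\Psi_{s_1,\dots,s_{k-1}}(\zeta)\,d\zeta.
$$

These are the $\mathfrak{so}_{2k+1}$ Whittaker functions [GLO12], in the normalization of [BZ19]. Put

$$
\mathfrak s(s)=\prod_{i}\frac1{\Gamma(\pm2s_i)}\prod_{i<j}\frac1{\Gamma(\pm s_i\pm s_j)}.
$$

The only fact about $\Psi$ that we quote is the Plancherel theorem; see Wallach [Wal92, Ch. 15] and Semenov-Tian-Shansky [STS94], and Chhaibi [Chh13] for this normalization.

**Theorem 4.1.** *There is a constant $c_k>0$ such that the map $f\mapsto\int f(\mu)\Psi_{\mathrm iy}(\mu)\,d\mu$, defined on smooth compactly supported functions, extends to an isometry from $L^2(\mathbb R_{>0}^k,d\mu)$ into $L^2(\mathbb R^k,c_k\,\mathfrak s(\mathrm iy)\,dy)$.*

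### 4.2. Sending a row to infinity

For $j\ge k-1$ consider the left part of the queue model,

$$
\Phi^{(k)}_{a_0,\dots,a_j}(\mu)=\int\prod_{i=0}^jW_{a_i}(\mu^{i-1},\nu^i,\mu^i).
$$

Here $\ell(\mu^i)=\min(k,i+1)$, the vector $\mu^j=\mu$ is fixed, and all other vectors are integrated out. Set $\Phi^{(0)}=1$. Integrating (2.4) shows that $\Phi^{(k)}$ is symmetric in its parameters, provided that their pairwise sums are positive.

**Lemma 4.2.** *If $|\operatorname{Re}s_r|<\min_ia_i$ for all $r$, then, with absolute convergence,*

$$
\int\Phi^{(k)}_{a_0,\dots,a_j}(\mu)\,\Psi_s(\mu)\,d\mu=\prod_{i=0}^j\prod_{r=1}^k\Gamma(a_i\pm s_r).
$$

*Proof.* Write $\mathbf a=(a_0,\dots,a_j)$, and let $s$ be real with $|s|<\min a_i$. We have $E((M,\zeta),\nu)=\nu_1/M+E(\nu,\zeta)$. Monotone convergence and the symmetry of $\Phi$ give

$$
\int\Phi^{(k)}_{\mathbf a}(\mu)R_s(\mu,\zeta)\,d\mu=\lim_{M\to\infty}M^s\,\Phi^{(k)}_{\mathbf a,s}(M,\zeta)=\lim_{M\to\infty}M^s\,\Phi^{(k)}_{s,\mathbf a}(M,\zeta).
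$$

In the last integral, rescale the first entry of every vector by $M$. This cancels $M^s$. The only remaining dependence on $M$ is a factor $1/M$ in the terms $\mu_2/\nu_1$, or in the terms $1/\nu_1$ if $k=1$. By monotone convergence, the first row decouples from the others, and these form $\Phi^{(k-1)}_{\mathbf a}(\zeta)$.

In the first row, use the two ratios $x,y$ of $\nu_1$ to its left and right neighbors on each edge. The edge with parameter $a_i$ contributes

$$
\iint x^{a_i+s}y^{a_i-s}e^{-x-y}\,\frac{dx\,dy}{xy}=\Gamma(a_i\pm s).
$$

Induction on $k$ proves the lemma for real $s_r$. The general case follows by analyticity, since $|\Psi_s|\le\Psi_{\operatorname{Re}s}$. ∎

**Proposition 4.3.** *If all $a_j>0$, then*

$$
\mathcal Z(a_0,\dots,a_{N+1})=c_k\int_{\mathbb R^k}\mathfrak s(\mathrm iy)\prod_{j=0}^{N+1}\prod_{r=1}^k\Gamma(a_j\pm \mathrm iy_r)\,dy.
$$

*Proof.* Cutting at position $k$ writes $\mathcal Z$ as the inner product of $\Phi^{(k)}_{a_0,\dots,a_k}$ and $\Phi^{(k)}_{a_{N+1},\dots,a_{k+1}}$. Each function has at least $k+1$ parameters. Its squared norm is therefore the partition function of a queue model, and is finite by Lemma 2.2.

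Each function also lies in $L^1(\Psi_0\,d\mu)$, by Lemma 4.2. Approximating in both norms, we see that its transform is the integral computed in that lemma. Now apply Theorem 4.1. ∎

### 4.3. Contour integral formula

**Definition 4.4.** The pair $(u,v)$ is *admissible* if none of $2u$, $2v$, $u+v$ is a nonpositive integer. In this case $\mathcal C$ is an upward contour which agrees with the imaginary axis outside a compact set. It has the points $u+n$ and $v+n$, $n\in\mathbb Z_{\ge0}$, on its right, and their negatives on its left. On the strip we require the same of the points $\alpha+n$.

The proof of the next lemma follows Peres [Per91].

**Lemma 4.5.** *The exponent $\lambda_k$ is real-analytic in $(u,v)\in(-\alpha,\infty)^2$.*

*Proof.* Choose $r$ such that $M=\wedge^k(T_r\cdots T_1)$ has positive entries, and let $M_1,M_2,\dots$ be independent copies. By Birkhoff's theorem [Bir57], $M$ contracts Hilbert's projective metric $d$ by a factor $\vartheta(M)<1$. The function $F(M,x)=\log(\|Mx\|_1/\|x\|_1)$ is 1-Lipschitz in $x$ for this metric. Put

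$$
e_n=\mathbb E\,F(M_n,M_{n-1}\cdots M_1\mathbf 1).
$$

The Cesàro averages of $e_n$ tend to $r\lambda_k$.

For complex $(u,v)$ near a real point, the inverse gamma densities define complex measures of total mass one, and each $e_n$ is analytic. Let $|\mathbb E|$ denote integration against the modulus. Comparing the initial vectors $M_1\mathbf 1$ and $\mathbf 1$ gives

$$
|e_{n+1}-e_n|\le|\mathbb E|[1]\cdot|\mathbb E|[d(M\mathbf 1,\mathbf 1)]\cdot\big(|\mathbb E|[\vartheta(M)]\big)^{n-1}.
$$

On a small neighborhood the first two factors are bounded, and $|\mathbb E|[\vartheta]$ stays below a constant less than one. So $e_n$ converges uniformly there. ∎

Let $\psi=\Gamma'/\Gamma$, and set

$$
\rho_N(s)=\mathfrak s(s)\prod_{r=1}^k\Gamma(u\pm s_r)\,\Gamma(v\pm s_r)\Big(\frac{\Gamma(\alpha\pm s_r)}{\Gamma(\alpha)^2}\Big)^N.
$$

**Theorem 4.6.** *For admissible $u,v>-\alpha$,*

$$
\lambda_k\int_{\mathcal C^k}\rho_N(s)\,ds=-\int_{\mathcal C^k}\sum_{r=1}^k\big(\psi(\alpha+s_r)+\psi(\alpha-s_r)\big)\rho_N(s)\,ds. \tag{4.1}
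$$

*Proof.* For $u,v>0$, combine (3.6) with Proposition 4.3. By Lemma 4.5, $\lambda_k$ extends analytically to a connected complex neighborhood of $(-\alpha,\infty)^2$. Removing the inadmissible complex lines leaves this neighborhood connected, and both integrals are analytic on what remains. ∎

**Remark 4.7.** The case $N=2k$ gives an independent check. There $\det T_1=\prod_jw_j\cdot\sum_{j\text{ even}}w_j^{-1}$, where $w_j$ is the weight at position $j$. Hence

$$
\lambda_k=\psi(N\alpha+u+v)-\psi(\alpha+u)-\psi(\alpha+v)-(N-1)\psi(2\alpha).
$$

On the other hand, Gustafson's integral [Gus94] evaluates Proposition 4.3 as a constant times $\prod_{i<j}\Gamma(a_i+a_j)/\Gamma(\sum_ja_j)$. Formula (3.6) then gives the same value.

## 5. Open KPZ equation from the strip

We pass to the continuum and derive the results announced in Section 1.2.

### 5.1. Lyapunov spectrum

Let $p_t(x,y)$ be the heat kernel of $\frac12\partial_x^2$ with the boundary conditions (1.1). The propagator is the chaos series

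$$
G_{t,0}(x,y)=\sum_{r\ge0}\ \int\limits_{0<t_1<\dots<t_r<t}\ \int\limits_{[0,L]^r}\ \prod_{l=0}^rp_{t_{l+1}-t_l}(x_{l+1},x_l)\prod_{l=1}^r\xi(dt_l\,dx_l), \tag{5.1}
$$

where $(t_0,x_0)=(0,y)$ and $(t_{r+1},x_{r+1})=(t,x)$. The operators $G_{t,t'}$ on $L^2[0,L]$ are Hilbert–Schmidt and form a cocycle with independent increments. By Kingman's theorem, the limit

$$
\Lambda_k=\lim_{t\to\infty}\frac1t\log\|\wedge^kG_{t,0}\|
$$

exists almost surely along any arithmetic progression. It does not depend on the step, because the mean is subadditive in $t$ and locally bounded above. We set $\gamma_k=\Lambda_k-\Lambda_{k-1}$.

To approximate (1.1), take a strip with

$$
\delta=L/N,\qquad \alpha=\delta^{-1}+\tfrac12,
$$

and boundary parameters $u_N,v_N$. If $u$ is finite we require $u_N\to u$, and if $u=\infty$ we take $u_N=\alpha$. The same applies to $v$. Put

$$
\Lambda_k^N=\delta^{-2}\big(\tfrac12\lambda_k-k\log\delta\big).
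$$

**Proposition 5.1.** *As $N\to\infty$, $\Lambda_k^N\to\Lambda_k$ in $[-\infty,\infty)$.*

The proof is given in Appendix A.

**Theorem 5.2.** *Let $L>0$ and $u,v\in(-\infty,\infty]$. Then $\Lambda_k$ is finite, and it is continuous in those of $u,v$ that are finite. If $(u,v)$ is admissible, then $\tau_k(L)\ne0$ and*

$$
\Lambda_k=-\frac k{24}+\frac12\,\partial_L\log|\tau_k(L)|. \tag{5.2}
$$

*Proof.* Let $(u,v)$ be admissible, and keep the finite boundary parameters independent of $N$. By Stirling's formula, locally uniformly in $s$,

$$
\Big(\frac{\Gamma(\alpha\pm s)}{\Gamma(\alpha)^2}\Big)^N\to e^{Ls^2},\qquad -\frac{\psi(\alpha+s)+\psi(\alpha-s)+2\log\delta}{2\delta^2}\to\frac{s^2}2-\frac1{24}. \tag{5.3}
$$

A Dirichlet wall only raises the power $N$ by one, up to a constant that cancels in (4.1).

For $s=\mathrm iy$, the second expression in (5.3) is $O(1+y^2)$ uniformly in $N$, by the series for $\psi$. For the first we use

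$$
\frac{|\Gamma(\alpha+\mathrm iy)|^2}{\Gamma(\alpha)^2}=\prod_{n\ge0}\Big(1+\frac{y^2}{(\alpha+n)^2}\Big)^{-1}\le\exp\Big(-\frac{y^2}{\alpha+|y|}\Big).
$$

The other factors of $\rho_N$ grow at most exponentially. So dominated convergence applies in (4.1). The integral of $\rho_N$ tends to

$$
I(L)=\int_{\mathcal C^k}\mathfrak s(s)\prod_r\Gamma(u\pm s_r)\Gamma(v\pm s_r)\,e^{Ls_r^2}\,ds,
$$

and $\Lambda_k^N\int\rho_N$ tends to $\frac12I'(L)-\frac k{24}I(L)$. The reflection formula gives

$$
\frac{\pi^2}{\Gamma(\pm s_i\pm s_j)}=(s_i^2-s_j^2)(\sin^2\pi s_i-\sin^2\pi s_j).
$$

By Andréief's identity, $I$ is therefore a nonzero constant multiple of $\tau_k$.

If $u,v>0$, the integrand of $I$ is positive almost everywhere on the imaginary axes, so Proposition 5.1 yields (5.2). Monotonicity passes to the limit, and gives

$$
\Lambda_k(u,v)\ge\Lambda_k\big(\max(u,1),\max(v,1)\big).
$$

Hence $\Lambda_k$ is always finite, and it is locally bounded below as a function of $L$. For every admissible pair we conclude that

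$$
\tfrac12\tau_k'=\big(\Lambda_k+\tfrac k{24}\big)\tau_k. \tag{5.4}
$$

We next show that $\tau_k$ has no zeros. Move $\mathcal C$ to the imaginary axis in (1.2). A linear combination of the $f_j$ becomes a Laplace transform tending to zero as $L\to\infty$, plus an exponential polynomial with positive exponents. If the sum vanishes identically, both parts do, and then the combination is trivial. So the $f_j$ are linearly independent real-analytic functions, and $\tau_k\not\equiv0$. At a zero $L_0$ we would have $\tau_k'/\tau_k\to-\infty$ as $L\uparrow L_0$. This contradicts (5.4) and the local lower bound.

Finally, continuity follows by a diagonal argument, since Proposition 5.1 allows arbitrary convergent sequences $u_N,v_N$. ∎

**Corollary 5.3.** *For $u=v=\infty$ the exponents are given by (1.4).*

*Proof.* The function $\sin(2\pi s)\sin^{2j-2}(\pi s)$ is a combination of $\sin(2\pi rs)$, $r\le j$, with nonzero top coefficient. So we may replace $f_j$ by

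$$
\int_{\mathbb R}y\sinh(2\pi jy)\,e^{-Ly^2}dy=\mathrm{const}\cdot L^{-3/2}e^{\pi^2j^2/L}.
$$

The Wronskian of these functions is a constant times $L^{-k(2k+1)/2}\exp\big(\pi^2L^{-1}\sum_{j\le k}j^2\big)$. ∎

In particular, for Dirichlet walls and $k/L\to\varrho$ with $L\to\infty$,

$$
\frac{\Lambda_k}L\to-\frac{\pi^2\varrho^3}6-\frac{\varrho^2}2-\frac{\varrho}{24}.
$$

The quadratic term is the contribution of disorder predicted in [Kar87], [EK01].

### 5.2. Synchronization

Let $u,v$ be finite. Define

$$
d_n=\sup\ \operatorname*{osc}_{x\in[0,L]}\big(h(n,x)-\tilde h(n,x)\big),
$$

where the supremum is over pairs of solutions with the same noise and continuous initial data. We use the known fact that $G_{1,0}$ has an almost surely continuous and strictly positive kernel on $[0,L]^2$; see [Par22].

**Corollary 5.4.** *Almost surely, $\frac1n\log d_n\to\gamma_2-\gamma_1<0$. For admissible $(u,v)$ this limit equals $-\frac12\partial_L\log|\tau_1^2/\tau_2|$.*

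*Proof.* Write $G=G_{n,0}$. The quantity $d_n$ is the projective diameter of the image of $G$, so

$$
1-e^{-d_n}=\sup_{x,x',y,y'}\frac{G(x,y)G(x',y')-G(x,y')G(x',y)}{G(x,y)G(x',y')}. \tag{5.5}
$$

By [Bir57], $\tanh(d_n/4)$ is the contraction ratio of $G$, and is therefore submultiplicative. Kingman's theorem gives it a deterministic, strictly negative exponential rate. This is also the rate of $d_n$ and of (5.5). It remains to identify the rate in probability.

Factor $G=G_{n,n-1}G_{n-1,1}G_{1,0}$. The ratio $\sup G/\inf G$ is bounded by the product of the same ratios for the two outer factors, so it is tight. Hence the denominator in (5.5) is $e^{2n\gamma_1+o(n)}$, uniformly in its arguments.

The supremum of the numerator is at least a constant times $\|\wedge^2G\|$. It is at most a tight factor times $\|\wedge^2G_{n-1,1}\|$. So it equals $e^{n(\gamma_1+\gamma_2)+o(n)}$. ∎

### 5.3. Phase diagram

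**Corollary 5.5.** *Let $u\le v$ be finite and admissible, and let $b\in\{0,1,2\}$ be the number of negative parameters among them. The following hold as $L\to\infty$, with error $O(L^{-2})$.*

- *If $u<0$, then $\gamma_1=-\frac1{24}+\frac{u^2}2+\frac{\mathbf 1_{u=v}}{2L}$.*
- *If $v<0$, then $\gamma_2=-\frac1{24}+\frac{v^2}2-\frac{\mathbf 1_{u=v}}{2L}$.*
- *For each $m\ge1$, $\gamma_{b+m}=-\frac1{24}-\frac{4m-1}{4L}$.*

*Proof.* Say that $f$ has *type* $(\theta,d)$ if it has an asymptotic expansion $e^{\theta L}L^d(c_0+c_1L^{-1}+\cdots)$, with $c_0\ne0$, which can be differentiated termwise any number of times. Suppose that $f_1,\dots,f_k$ have distinct types $(\theta_j,d_j)$. Induction with the identity

$$
\operatorname{Wr}(f_1,\dots,f_k)=f_1^k\operatorname{Wr}\big((f_2/f_1)',\dots,(f_k/f_1)'\big)
$$

shows that $\tau_k/\tau_{k-1}$ has type

$$
\big(\theta_k,\ d_k-\#\{j<k:\theta_j=\theta_k\}\big). \tag{5.6}
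$$

In (1.2) we may replace $\sin^{2j-2}\pi s$ by any monic polynomial of degree $j-1$ in $x=\sin^2\pi s$. Build these polynomials by multiplying successively by $x-\sin^2\pi u$ if $u<0$, then by $x-\sin^2\pi v$ if $v<0$, and afterwards by $x$. The identity

$$
(\sin^2\pi s-\sin^2\pi u)\,\Gamma(u\pm s)=-\frac{\pi^2}{\Gamma(1-u\pm s)}
$$

shows that each of the first $b$ factors removes one family of poles.

Now move the contour to the imaginary axis. The integrand is even, so opposite poles contribute equally.

- If $u<0$, the poles $\pm u$ dominate $f_1$. They are double for $u=v$ and simple otherwise. So $f_1$ has type $(u^2,\mathbf 1_{u=v})$.
- If $v<0$, the simple poles $\pm v$ dominate $f_2$. The residue is nonzero because $1-u\pm v>0$ and $2v\notin\mathbb Z$. So $f_2$ has type $(v^2,0)$.
- For $f_{b+m}$ no poles are crossed, and the integrand vanishes at $s=0$ to order exactly $2m$. By Watson's lemma its type is $(0,-m-\frac12)$.

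Substitute these types into (5.6) and (1.3). ∎

Thus each wall with a negative parameter binds exactly one polymer.

## Appendix A. Convergence of Lyapunov exponents

Here we prove Proposition 5.1. Convergence at finite times gives an upper bound on $\limsup\Lambda_k^N$. The matching lower bound uses positivity and log-concavity.

### A.1. Convergence at finite times

The time $nL^2$ corresponds to $nN^2$ steps of (3.1). For odd $i,j$, with $x\in[(i-1)\delta,(i+1)\delta)$ and $y\in[(j-1)\delta,(j+1)\delta)$, put

$$
G_n^N(x,y)=(2\delta)^{-1}\delta^{-nN^2}\big(T_{nN^2/2}\cdots T_1\big)_{ij}.
$$

Write $G_n=G_{nL^2,0}$. The following lemma uses the chaos method of Alberts–Khanin–Quastel [AKQ14]; see Wu [Wu20] for a single wall.

**Lemma A.1.** *The weights can be coupled to $\xi$ so that the following hold for all $n$ and $q<\infty$. For large $N$, the variables $G_n^N(x,y)$ are bounded in $L^q(\mathbb P)$, uniformly in $N,x,y$. If $(x_N,y_N)\to(x,y)\in(0,L)^2$, then $G^N_n(x_N,y_N)\to G_n(x,y)$ in $L^q(\mathbb P)$.*

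*Proof.* **Step 1: the mean.** Write $w_{t,j}/\delta=m_j(1+\eta_{t,j})$ with $\eta$ centered. Then $m_j=\frac12$ in the bulk and at a Dirichlet wall. At a Robin wall, $m_0=(1+\delta(u_N-\frac12))^{-1}$, and similarly for $m_N$. Let $P$ be the mean one-step matrix, and $p_t^N=P^t/(2\delta)$. We claim that

$$
p_t^N(i,j)\le C(t\delta^2)^{-1/2}\qquad(1\le t\le nN^2). \tag{A.1}
$$

We also claim that $p^N_t(i,j)\to p_\tau(x,y)$ when $(t\delta^2,i\delta,j\delta)\to(\tau,x,y)\in(0,\infty)\times(0,L)^2$ with the correct parity.

Let $P_0$ be obtained from $P$ by setting $m_j=1$ at the Robin walls. It is the kernel of a simple random walk, reflected at these walls and killed beyond the others. Both claims for $P_0$ follow from the method of images and the local limit theorem. The limit $p^0$ has Neumann conditions in place of Robin ones. When the terminal site lies on a reflecting wall, the limit is $\frac12p^0$.

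Expand $P^t$ in the two perturbations $m_0-1$ and $m_N-1$, which are $O(\delta)$. By Dirichlet's integral, the contribution of order $r$ to $p^N_t$ is at most

$$
C^{r+1}(t\delta^2)^{(r-1)/2}\big/\Gamma\big(\tfrac{r+1}2\big).
$$

This proves (A.1). Each term is a Riemann sum with time spacing $2\delta^2$. The terms converge to those of the Duhamel series for

$$
p_\tau(x,y)=p^0_\tau(x,y)-\frac{u-\frac12}2\int_0^\tau p^0_{\tau-t}(x,0)\,p_t(0,y)\,dt-\frac{v-\frac12}2\int_0^\tau p^0_{\tau-t}(x,L)\,p_t(L,y)\,dt,
$$

where the term of a Dirichlet wall is absent. This is the integral equation of the Robin heat kernel.

**Step 2: the chaos series.** Expand $G_n^N$ in the variables $\eta$. The terminal site contributes a factor $1+\eta$, which tends to one in every $L^q$. Apart from that factor, the term of order $r$ is

$$
\sum F_r^N\prod_{l=1}^r2\delta\,\eta_{t_l,j_l},\qquad F_r^N=\prod_{l=0}^rp^N_{t_{l+1}-t_l}(j_{l+1},j_l).
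$$

The sum is over sites with $0<t_1<\dots<t_r<nN^2$.

Assign to $(t,j)$ the cell $((t-1)\delta^2,t\delta^2]\times((j-1)\delta,(j+1)\delta)$, cut off at the walls. View $F_r^N$ as a step function on products of cells. Apply (A.1) to $(p^N)^{q-1}$, and use the semigroup property for the remaining spatial sum. For $2\le q<3$ this gives

$$
\|F_r^N\|_q^q\le C^{r+1}\big/\Gamma\big((r+1)(3-q)/2\big). \tag{A.2}
$$

By Step 1 and the case $q=5/2$, the functions $F_r^N$ converge in $L^2$ to the integrand of (5.1).

Realize each weight as an increasing function of the integral of $\xi$ over its cell. In the bulk, $\eta$ is asymptotically Gaussian with variance $\delta/(2-\delta)$. Hence

$$
2\delta\eta=\xi(\text{cell})+o(\delta^{3/2})\quad\text{in }L^2(\mathbb P).
$$

At all sites, $\|2\delta\eta\|_q\le C_q\delta^{3/2}$ for large $N$. The cells at the walls have vanishing total area, so they are negligible. Thus each chaos term converges in $L^2(\mathbb P)$.

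Finally, applying Burkholder's inequality $r$ times bounds the $L^q(\mathbb P)$ norm of the $r$-th term by $C_q^r\|F_r^N\|_2$. By (A.2) this is summable in $r$, uniformly in $N,x,y$. Both assertions follow. ∎

Let $\mathbb X=\{0<x_1<\dots<x_k<L\}$. The operator $K_n=\wedge^kG_n$ acts on $L^2(\mathbb X)$ with kernel $\det[G_n(x_i,y_j)]$. Define $K_n^N$ in the same way. By Lemma A.1, $K_n^N\to K_n$ in every $L^q(\mathbb P)$, both in Hilbert–Schmidt norm and along convergent sequences of points of $\mathbb X^2$. In particular, $K_n(\mathbf x,\mathbf y)$ is nonnegative, and it is bounded and continuous in $L^q(\mathbb P)$.

### A.2. Positivity and log-concavity

**Lemma A.2.**

1. *If $\mathbb P(K_n^N(\mathbf x,\mathbf y)>e^c)>1-e^{-1}$, then $\mathbb E\log K_n^N(\mathbf x,\mathbf y)\ge c$.*
2. *For each $\mathbf x\in\mathbb X$, almost surely $K_1(\mathbf x,\cdot)$ and $K_1(\cdot,\mathbf x)$ are positive almost everywhere.*

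*Proof.* By the path expansion, $Y=\log K_n^N(\mathbf x,\mathbf y)$ is a convex function of the variables $\log w_{t,j}$. These have log-concave densities. By Prékopa's theorem [Pré73], the distribution function $F$ of $Y$ is log-concave. Jensen's inequality gives

$$
\log F(\mathbb EY)\ge\mathbb E\log F(Y)\ge-1,
$$

which proves the first claim.

Log-concavity passes to the limit function $c\mapsto\mathbb P(K_1(\mathbf x,\mathbf y)\le e^c)$. A bounded concave function on $\mathbb R$ is constant. So $K_1(\mathbf x,\mathbf y)$ is either almost surely positive or almost surely zero.

Disjoint paths carry independent weights. Taking expectations on the strip and passing to the limit, we get

$$
\mathbb EK_1(\mathbf x,\mathbf y)=\det[p_{L^2}(x_i,y_j)].
$$

The functions $p_{L^2}(x_i,\cdot)$ are real-analytic and linearly independent. So this determinant is nonzero for almost every $\mathbf y$, and the second claim follows by Fubini's theorem. The other variable is handled in the same way. ∎

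**Lemma A.3.** *Suppose that $\Lambda_k>-\infty$, and let $\mathcal B\subset\mathbb X$ be a compact box. For every $\varepsilon>0$ there are arbitrarily large $n$ such that*

$$
\mathbb P\big(K_{n+2}(\mathbf x,\mathbf y)>e^{n(L^2\Lambda_k-\varepsilon)}\big)\ge0.9\qquad\text{for all }\mathbf x,\mathbf y\in\mathcal B.
$$

*Proof.* Write $K_n=M_n\cdots M_1$, with i.i.d. compact factors. Since $\frac1n\mathbb E\log\|K_n\|\to L^2\Lambda_k$, there is an infinite set $\mathcal N$ of values $n$ for which

$$
Y_n=\log\|K_n\|-\log\|M_{n-1}\cdots M_2\|
$$

has mean at least $2L^2\Lambda_k-1$. We also have $Y_n\le\log\|M_n\|+\log\|M_1\|$. So $(Y_n)_{n\in\mathcal N}$ is bounded in $L^1$.

Now $K_n/\|K_n\|=e^{-Y_n}M_nQM_1$ with $\|Q\|=1$. As $M,M'$ range over a norm-compact set of compact operators and $Q$ over the unit ball, the products $MQM'$ form a norm-precompact set. Hence the laws of $K_n/\|K_n\|$, $n\in\mathcal N$, are tight in operator norm. Their limit points are supported on positivity-preserving operators of norm one.

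Consider the identity

$$
\frac{K_{n+2}(\mathbf x,\mathbf y)}{\|M_{n+1}\cdots M_2\|}=\Big\langle M_{n+2}(\mathbf x,\cdot),\ \frac{M_{n+1}\cdots M_2}{\|M_{n+1}\cdots M_2\|}\,M_1(\cdot,\mathbf y)\Big\rangle.
$$

The laws of the two vectors in $L^2(\mathbb X)$ depend continuously on $\mathbf x,\mathbf y\in\mathcal B$. By Lemma A.2 they are concentrated on almost everywhere positive functions. Therefore every subsequential limit in law of the right-hand side, with $n\in\mathcal N$ and $\mathbf x,\mathbf y\in\mathcal B$ varying, is almost surely positive.

The ratio is thus bounded away from zero in probability, uniformly in these variables. To conclude, use $\frac1n\log\|K_n\|\to L^2\Lambda_k$. ∎

*Proof of Proposition 5.1.* By subadditivity, $nL^2\Lambda_k^N\le\mathbb E\log\|K_n^N\|$. The positive parts of these logarithms are uniformly integrable. Fatou's lemma, followed by $n\to\infty$, gives

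$$
\limsup_N\Lambda_k^N\le\Lambda_k.
$$

For the lower bound we may assume $\Lambda_k>-\infty$. Take $\mathcal B$ of positive volume, and take $\varepsilon$ and $n$ as in Lemma A.3. By convergence along sequences and the compactness of $\mathcal B$, the same bound holds for $K_{n+2}^N$ when $N$ is large, with $0.8$ in place of $0.9$. Lemma A.2 then gives

$$
\mathbb E\log K^N_{n+2}(\mathbf x,\mathbf y)\ge n(L^2\Lambda_k-\varepsilon),\qquad \mathbf x,\mathbf y\in\mathcal B.
$$

Compose $r$ independent copies of $K^N_{n+2}$, and restrict all $r+1$ integration variables to $\mathcal B$. Jensen's inequality for the uniform measure on $\mathcal B^{r+1}$ yields

$$
\mathbb E\log\big\langle\mathbf 1_{\mathcal B},K^N_{r(n+2)}\mathbf 1_{\mathcal B}\big\rangle\ge(r+1)\log\operatorname{vol}\mathcal B+rn(L^2\Lambda_k-\varepsilon).
$$

Letting $r\to\infty$, we obtain

$$
(n+2)L^2\Lambda_k^N\ge\log\operatorname{vol}\mathcal B+n(L^2\Lambda_k-\varepsilon).
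$$

Send $N\to\infty$, then $n\to\infty$, and finally $\varepsilon\to0$. This gives $\liminf_N\Lambda_k^N\ge\Lambda_k$. ∎
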